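\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
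\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Metric rigidity]{Metric rigidity in noncommutative Choquet theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the norm geometry of the first level of a noncommutative state space, known only up to bounded distortion, controls its completely positive structure in two ways.

First, a von Neumann algebra that is the range of a bounded projection on a larger C*-algebra is the range of a conditional expectation. In particular, a von Neumann algebra that is complemented in $\B(H)$ as a Banach space is injective. This yields a selection theorem for arbitrary compact noncommutative convex sets.

Second, a von Neumann algebra whose predual is crudely finitely representable in the trace class is QWEP. Hence QWEP, and with it Connes embeddability, is invariant under isomorphisms of Banach spaces. This yields a dichotomy for noncommutative simplices: their finite sets of scalar points embed into density matrices either almost isometrically or with no uniform bound on the distortion.
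\end{abstract}

\subjclass[2020]{Primary 46A55, 46L07, 46L10; Secondary 46B07, 46L52}
\keywords{noncommutative simplices, conditional expectations, injectivity, QWEP, finite representability}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A Choquet simplex behaves in many ways like a set of probability measures. Every continuous affine surjection onto a simplex has an affine section. Also, every finite subset of a simplex, with its norm metric, embeds almost isometrically into a finite dimensional simplex.

In the noncommutative Choquet theory of Davidson and Kennedy \cite{DK}, a compact convex set is replaced by a compact nc (noncommutative) convex set $K=\coprod K_n$, and probability measures are replaced by unital completely positive maps on a C*-algebra $\rC(K)$. Kennedy and Shamovich \cite{KS} identified the simplices in this theory. They include the nc state spaces of all unital C*-algebras.

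Both of the facts above fail for nc simplices, and the failures lead to two central notions in operator algebras. Affine sections correspond to conditional expectations, and hence to injectivity. Embeddings into the state spaces of matrix algebras correspond to Kirchberg's property QWEP, and hence to the Connes embedding problem.

By theorems of Tomiyama and Kirchberg, each of these notions can be read off from the \emph{isometric} geometry of the first level $K_1$. This is possible because isometries preserve Jordan products. A bounded linear map preserves no algebraic structure and need not be completely bounded. It is therefore natural to ask whether the classical picture is restored once signed measures and bounded distortion are allowed. In this paper we prove that it is not. In both cases, the condition with an arbitrary constant implies the condition with constant one.

Our first main result, Theorem \ref{thm:projection}, states that if a von Neumann algebra $M$ is the range of a bounded projection on a C*-algebra containing it, then it is the range of a conditional expectation. Thus $M\subseteq\B(H)$ is complemented if and only if it is injective. Haagerup and Pisier \cite{HP} showed that the free group factors are not complemented. For completely bounded projections, the theorem is due to Christensen and Sinclair \cite{CS94,CS95}, Pisier \cite{P95} and Haagerup (see \cite[Chapter 23]{P20}). This covers bounded projections onto properly infinite algebras, and Christensen \cite{Chr} treated factors with property $\Gamma$. To our knowledge, the case of a general $\mathrm{II}_1$ factor has remained open.

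As an application, we obtain a selection theorem for a continuous affine surjection $L\to K$ of arbitrary compact nc convex sets. It has a section respecting direct sums and unitary equivalence if and only if states on $\rC(K)$ can be lifted to states on $\rC(L)$ in a Lipschitz manner.

Our second main result, Theorem \ref{thm:qwep}, states that if the finite dimensional subspaces of a predual $M_*$ embed into the trace class $S_1$ with bounded distortion, then $M$ is QWEP. Kirchberg \cite{Kir} proved this when the distortion can be taken arbitrarily close to one. Consequently, the negative solution of the Connes embedding problem \cite{JNVWY} provides a predual that is not finitely representable in $S_1$. As far as we know, it had not been ruled out that every predual is finitely representable in $S_1$ up to a constant, or that every von Neumann algebra is a Banach space quotient of some $\B(H)$. Our theorem shows that only the QWEP algebras have either property. It follows that Connes embeddability of a $\mathrm{II}_1$ factor depends only on the isomorphism class of the underlying Banach space.

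The corresponding statement for injectivity is false, since Pisier \cite{P21} showed that the free group factors are isomorphic to $\B(\ell^2)$ as Banach spaces. For recent progress on the parallel question about complemented ideals, see the work of Zhao and Dong \cite{ZD}.

The two proofs face the same obstacle. Writing a $\mathrm{II}_1$ factor as $\cM_n\otimes N$ gives control of $n\times n$ matrices over $N$. But $N$ changes with $n$, and its failure to be injective or QWEP might be visible only in much larger matrices. For the first theorem, we use the little Grothendieck inequality to convert control at level $n$ into an inequality with error $O(1/n)$ that holds for all elements at once. For the second, we construct a linear map on $N$ that sends every unitary close to a unitary, and then remove the error by an extremal argument that requires only $L^2$-bounds.

Several earlier ideas enter the second proof. We use the blocking argument from James's non-distortion theorem \cite{Jam} and Connes' method of replacing densities by spectral projections \cite{Con}. The extremal argument is in the spirit of the averaging technique of Christensen and Sinclair \cite{CS95}, and Proposition \ref{prop:criterion} was suggested by the inverse theorem of Gowers and Hatami \cite{GH}. As in \cite{Kir}, the embedding finally comes from a Jordan homomorphism.

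\section{Preliminaries}

\subsection{Noncommutative convex sets}

We follow the notation of \cite{DK}. In particular, $\cM_n$ denotes the $n\times n$ matrices. A compact nc convex set $K$ is identified with the nc state space of the operator system $\rA(K)$ of continuous affine nc functions on $K$.

An \emph{nc map} is a graded map that respects direct sums and is unitarily equivariant. The bounded nc maps from $K$ into $\coprod\cM_n$ form a von Neumann algebra $\rB(K)$, and $\rC(K)$ is the C*-subalgebra generated by $\rA(K)$. It is shown in \cite[Section 4.3]{DK} that $\rB(K)=\rC(K)^{**}$.

By \cite{KS}, $K$ is an \emph{nc simplex} if and only if $\rA(K)^{**}$ is unitally completely order isomorphic to a von Neumann algebra $M$. In this case $K_1$ is the set of normal states on $M$. We always give sets of states the norm metric.

\subsection{Weak expectations}

A \emph{conditional expectation} is a unital completely positive projection onto a C*-subalgebra. It is not assumed to be normal. By Tomiyama's theorem, every unital positive projection onto a C*-subalgebra is a conditional expectation. We will use the following known result.

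\begin{thm}[{\cite{CS95}, \cite[Chapter 23]{P20}}]\label{thm:cb}
If there is a completely bounded projection from a von Neumann algebra onto a von Neumann subalgebra, then there is a conditional expectation onto that subalgebra.
\end{thm}

A C*-algebra $A\subseteq\B(H)$ has the \emph{weak expectation property} if the inclusion $A\to A^{**}$ extends to a completely positive contraction on $\B(H)$. A quotient of such an algebra is said to be \emph{QWEP}. We need the following results of Kirchberg \cite{Kir} (see also \cite{Oz,P20}).
\begin{enumerate}
\item[(Q1)] QWEP passes to quotients, $\ell^\infty$-products, opposite algebras, matrix algebras, corners and ranges of conditional expectations.
\item[(Q2)] A C*-algebra $A$ is QWEP if and only if $A^{**}$ is QWEP.
\item[(Q3)] A von Neumann algebra is QWEP if it is the weak* closure of an increasing union of QWEP subalgebras, not necessarily unital.
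\item[(Q4)] A von Neumann algebra $M$ is QWEP if and only if $M_*$ is finitely representable in $S_1$ (see Definition \ref{defn:fr}).
\end{enumerate}

A von Neumann algebra is \emph{tracial} if it is equipped with a faithful normal tracial state, denoted by $\tau$. By (Q1), tracial ultraproducts and von Neumann subalgebras of tracial QWEP algebras are QWEP.

\subsection{Inequalities}

We will use both forms of the noncommutative Grothendieck inequality of Pisier and Haagerup.

\begin{thm}[\cite{Haa}]\label{thm:GT}
Let $A$ and $B$ be C*-algebras.
\begin{enumerate}
\item For a bounded linear map $T$ from $A$ into a Hilbert space, there are states $\phi,\psi$ on $A$ such that
\[ \|Tx\|^2\le\|T\|^2\big(\phi(x^*x)+\psi(xx^*)\big). \]
\item For a bounded bilinear form $V$ on $A\times B$, there is a positive functional $\omega$ on $B$ such that
\[ |V(x,y)|\le\|x\|\,\omega(y^*y+yy^*)^{1/2}. \]
\end{enumerate}
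\end{thm}

We identify $M_*$ with Haagerup's space $L^1(M)$, which lies in a $*$-algebra of measurable operators. By \cite[Theorem A.1]{RX}, for $y,z\in L^1(M)$,
\begin{equation}\label{eq:clarkson}
\|y+z\|_1=\|y-z\|_1=\|y\|_1+\|z\|_1\iff y^*z=yz^*=0.
\end{equation}

Let $a,b$ be positive operators affiliated with an algebra having a faithful normal finite trace $\tr$. Left multiplication by $a$ and right multiplication by $b$ commute on $L^2$. Hence there is a finite positive measure $m$ on $[0,\infty)^2$, the \emph{joint distribution} of $a$ and $b$, such that
\begin{equation}\label{eq:joint}
\tr(\phi(a)\psi(b))=\int\phi(s)\psi(t)\,dm(s,t)
\end{equation}
for all non-negative Borel functions $\phi,\psi$.

Finally, a positive singular functional on a tracial von Neumann algebra vanishes on projections of trace arbitrarily close to $1$. This follows from \cite[Theorem III.3.8]{Tak} by taking a maximal orthogonal family of null projections.

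\subsection{Jordan homomorphisms}

A unital linear map between C*-algebras that sends unitaries to unitaries is a Jordan $*$-homomorphism \cite{RD}. A Jordan $*$-homomorphism into a von Neumann algebra is an orthogonal sum of a $*$-homomorphism and a $*$-antihomomorphism \cite{Sto}. We write $\rU(A)$ for the unitary group of $A$, and $\dist_1$ for distance in $L^1$.

\begin{lem}\label{lem:jordan}
Let $A$ be a unital C*-algebra, let $\cP_i$ be tracial von Neumann algebras and let $\sigma_i:A\to L^1(\cP_i)$ be unital linear maps. Suppose that, along an ultrafilter, $\dist_1(\sigma_i(u),\rU(\cP_i))\to0$ for every $u\in\rU(A)$. Then there is a unital Jordan $*$-homomorphism $\pi$ from $A$ into the tracial ultraproduct of the $\cP_i$ such that a bounded family $(y_i)$ represents $\pi(x)$ if and only if $\|\sigma_i(x)-y_i\|_1\to0$.
\end{lem}

\begin{proof}
Since the unitaries span $A$, such a bounded family exists for each $x$. Any two of them represent the same element of the ultraproduct. The resulting map is unital and linear, and it sends unitaries to unitaries.
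\end{proof}

\section{Bounded projections}

\subsection{Sections and projections}

Let $D\to C$ be a continuous affine surjection of compact convex sets, so that $\rA(C)\subseteq\rA(D)$. Affine sections correspond to unital positive maps $\rA(D)\to\rA(C)^{**}$ extending the inclusion. If $C$ is a simplex, then such a map exists because $\rA(C)^{**}$ is a commutative von Neumann algebra, and so is injective. In the noncommutative setting these maps need not exist. We will show that nothing is gained by giving up positivity.

\begin{thm}\label{thm:projection}
Let $M$ be a von Neumann algebra that is a unital C*-subalgebra of a C*-algebra $B$. If there is a bounded linear projection from $B$ onto $M$, then there is a conditional expectation from $B$ onto $M$.
\end{thm}

\subsection{Rows and columns}

Let $P:B\to M$ be a projection of norm $C$, and suppose that $M=\cM_n\otimes N$. Then $B=\cM_n\otimes D$ with $N\subseteq D$. The average of $x\mapsto\alpha^*P(\alpha x\beta)\beta^*$ over $\alpha,\beta\in\rU(\cM_n)$ is an $\cM_n$-bimodule map. Hence there is a projection $Q:D\to N$ satisfying
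\begin{equation}\label{eq:Q}
\|\id_n\otimes Q\|\le C.
\end{equation}

\begin{lem}\label{lem:rowcol}
If $N$ is tracial, then there is a positive functional $\omega$ on $D$ with $\|\omega\|=4$ such that for all $x\in D$,
\[
C^{-2}\|Qx\|_2^2\le\min\Big\{\omega(xx^*)+\frac{\omega(x^*x)}n,\ \omega(x^*x)+\frac{\omega(xx^*)}n\Big\}.
\]
\end{lem}

\begin{proof}
Define $T:\cM_n\otimes D\to L^2(N)^n$ by $T([x_{ij}])=(Qx_{1j})_j$. By \eqref{eq:Q},
\[ \|T([x_{ij}])\|^2=\tau\Big(\sum_j(Qx_{1j})(Qx_{1j})^*\Big)\le C^2\|[x_{ij}]\|^2. \]
Let $\phi,\psi$ be the states from Theorem \ref{thm:GT}(1). Evaluating at $e_{1j}\otimes x$ gives
\[ C^{-2}\|Qx\|_2^2\le\phi(e_{jj}\otimes x^*x)+\psi(e_{11}\otimes xx^*). \]
Averaging over $j$, we obtain
\[ C^{-2}\|Qx\|_2^2\le\tfrac1n\phi(1\otimes x^*x)+\psi(1\otimes xx^*). \]
Using the first column in place of the first row gives two more states and the symmetric inequality. Let $\omega$ be the sum of the restrictions of the four states to $D$.
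\end{proof}

Let $H$ be the standard Hilbert space of $D^{**}$, regarded as a bimodule, and let $\xi$ be the vector in the natural positive cone representing $\omega$. Thus $\|\xi\|=2$, $\|x\xi\|^2=\omega(x^*x)$ and $\|\xi x\|^2=\omega(xx^*)$. The two estimates above combine into one.

\begin{lem}\label{lem:mean}
For all $x\in D$,
\[ \|Qx\|_2^2\le2C^2\ip{x\xi x^*,\xi}+\frac{16C^2}n\|x\|^2. \]
\end{lem}

\begin{proof}
Let $G\subseteq H\oplus H$ be the closure of $\{(x\xi,\xi x):x\in D\}$. By Lemma \ref{lem:rowcol}, the formula $R(x\xi,\xi x)=C^{-1}Qx$ defines a bounded linear map $R:G\to L^2(N)$ with
\[ \|R(a,b)\|^2\le\min\{\|b\|^2+\|a\|^2/n,\ \|a\|^2+\|b\|^2/n\}. \]
By Kaplansky's density theorem, $G$ contains $(y\xi,\xi y)$ for every $y\in D^{**}$.

Let $s\in D^{**}$ be the support of $\omega$, and let $\Delta$ be the modular operator of $\omega$ on $sHs$. For $y\in sD^{**}s$ we have $\Delta^{1/2}y\xi=\xi y$, and these vectors $y\xi$ form a core. So $G$ contains the graph of $\Delta^{1/2}$.

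Fix $x\in D$. Put $\zeta=sx\xi$, $\zeta_1=1_{[0,1]}(\Delta)\zeta$ and $\zeta_2=\zeta-\zeta_1$. Then $(x\xi,\xi x)$ is the sum of the two elements
\[ \big((1-s)x\xi+\zeta_1,\ \Delta^{1/2}\zeta_1\big),\qquad\big(\zeta_2,\ \Delta^{1/2}\zeta_2+\xi x(1-s)\big) \]
of $G$. Apply the first bound for $R$ to the first element and the second bound to the second. This gives
\[ C^{-2}\|Qx\|_2^2\le2\big(\|\Delta^{1/2}\zeta_1\|^2+\|\zeta_2\|^2\big)+\tfrac2n\big(\|x\xi\|^2+\|\xi x\|^2\big). \]
Since $\min\{t,1\}\le t^{1/2}$, the first bracket is at most $\ip{\zeta,\Delta^{1/2}\zeta}=\ip{x\xi,\xi x}=\ip{x\xi x^*,\xi}$. The second is at most $8\|x\|^2$.
\end{proof}

\subsection{Conditional expectations}

\begin{proof}[Proof of Theorem \ref{thm:projection}]
Let $P:B\to M$ be a projection of norm $C$. Call a central projection $z\in M$ good if there is a conditional expectation $E_z:zBz\to Mz$. If $(z_i)$ is an orthogonal family of good projections with sum $1$, then $b\mapsto\sum_iE_{z_i}(z_ibz_i)$ is a conditional expectation onto $M$. The hypothesis passes to every inclusion $Mz\subseteq zBz$. So by Zorn's lemma it suffices to find one nonzero good projection, and we may assume that $M$ is of type I, or properly infinite, or tracial of type $\mathrm{II}_1$.

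In the first case $M$ is injective. In the second case, the inclusion $M\subseteq B$ is isomorphic to $\cM_n\otimes M\subseteq\cM_n\otimes B$ for every $n$. A point-weak* cluster point of the corresponding maps in \eqref{eq:Q} is a completely bounded projection $B\to M$. Applying Theorem \ref{thm:cb} to its second adjoint gives a conditional expectation $B^{**}\to M^{**}$. Compose it with the canonical homomorphism $M^{**}\to M$ and restrict to $B$.

In the third case, fix $n\ge64C^2$ and write $M=\cM_n\otimes N$. We use the notation of the previous subsection. For $u\in\rU(N)$ and a projection $p\in N$, Lemma \ref{lem:mean} with $x=up$ gives
\[ \tau(p)\le2C^2\ip{p\xi p,u^*\xi u}+\tfrac14. \]
Let $\eta$ be the element of least norm in the closed convex hull of $\{u^*\xi u:u\in\rU(N)\}$. By uniqueness, $a\eta=\eta a$ for all $a\in N$. The last inequality persists with $\eta$ in place of $u^*\xi u$, so
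\[ \tau(p)\le4C^2\|p\eta\|+\tfrac14 \]
for every projection $p\in N$. Therefore the functional $a\mapsto\ip{a\eta,\eta}$ on $N$ is not singular.

Let $q$ be the central projection of $N^{**}\subseteq D^{**}$ that supports the normal functionals on $N$, and define $\rho(b)=\ip{bq\eta,q\eta}$ for $b\in D$. The vector $q\eta$ commutes with $N$, so $\rho(ab)=\rho(ba)$ for $a\in N$ and $b\in D$. Moreover, $\rho|_N$ is a nonzero normal trace. Let $z$ be its support, which is central in $N$.

For positive elements $a\in Nz$ and $b\in zDz$,
\[ 0\le\rho(ab)=\rho(a^{1/2}ba^{1/2})\le\|b\|\rho(a). \]
By the Radon--Nikodym theorem, there is a unique positive $E(b)\in Nz$ with $\rho(ab)=\rho(aE(b))$ for all $a\in Nz$. This defines a unital positive projection $E:zDz\to Nz$. The map $\id_n\otimes E$ shows that $1\otimes z$ is good.
\end{proof}

\begin{cor}
A von Neumann algebra $M\subseteq\B(H)$ is injective if and only if it is a complemented subspace of $\B(H)$. A unital C*-algebra $A\subseteq\B(H)$ has the weak expectation property if and only if the inclusion $A\to A^{**}$ has a bounded linear extension to $\B(H)$.
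\end{cor}

\begin{proof}
The first statement is the case $B=\B(H)$. For the second, a bounded extension $\B(H)\to A^{**}$ extends by weak* continuity to a projection of $\B(H)^{**}$ onto $A^{**}$, to which the theorem applies.
\end{proof}

\subsection{Noncommutative selection theorem}

Let $\theta:L\to K$ be a continuous affine surjection of compact nc convex sets. Composition with $\theta$ identifies $\rC(K)$ with a subalgebra of $\rC(L)$. Restriction of unital completely positive maps to this subalgebra is the analogue of the pushforward of measures, and we denote it by $\theta_*$.

\begin{thm}[Noncommutative selection theorem]\label{thm:selection}
The following are equivalent:
\begin{enumerate}
\item $\theta$ has a section that is an nc map.
\item $\theta_*$ has a section that is an affine nc map.
\item On scalar states, $\theta_*$ has a Lipschitz section.
\end{enumerate}
\end{thm}

\begin{proof}
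If $s$ is a section as in (1), then $\Phi(f)=f\circ s$ defines a homomorphism $\rC(L)\to\rB(K)$ fixing $\rC(K)$. Every nc state $\mu$ on $\rC(K)$ has a unique normal extension to $\rB(K)$, and $\mu\mapsto\mu\circ\Phi$ satisfies (2). An affine map between state spaces is a contraction, so (2) implies (3).

Suppose that (3) holds. Extend the section by positive homogeneity to a Lipschitz map $s:\rC(K)^*_+\to\rC(L)^*_+$. We linearize it by the method of Lindenstrauss \cite{Lin}. For $\phi\in\rC(K)^*_+$, let $\ell(\phi)$ be the weak* average of the bounded function
\[ \psi\mapsto s(\psi+\phi)-s(\psi) \]
with respect to an invariant mean on the commutative semigroup $\rC(K)^*_+$. Then $\ell$ is additive and Lipschitz, and $\ell(\phi)$ extends $\phi$. Hence $\ell$ extends to a bounded linear map $\rC(K)^*\to\rC(L)^*$ whose adjoint is a projection of $\rB(L)$ onto $\rB(K)$.

By Theorem \ref{thm:projection}, there is a conditional expectation $E:\rB(L)\to\rB(K)$. For $x\in K$, the map $a\mapsto E(a)(x)$ on $\rA(L)$ is a point of $L$ lying over $x$. This section is an nc map because each $E(a)$ is an nc function.
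\end{proof}

\begin{rem}
A H\"older section of exponent $1/2$ always exists. Indeed, represent $\rB(K)$ in standard form, extend the representation of $\rC(K)$ to a unital completely positive map $\Psi$ on $\rC(L)$, and send $\phi$ to $\ip{\Psi(\cdot)\xi_\phi,\xi_\phi}$, where $\xi_\phi$ is the positive vector representing $\phi$. The claim follows from the inequality $\|\xi_\phi-\xi_\psi\|^2\le\|\phi-\psi\|$.
\end{rem}

\section{Embeddings into the trace class}

\subsection{Finite representability}

If $C$ is a classical simplex, then $\rA(C)^*$ is an $L^1$-space, so its finite dimensional subspaces embed almost isometrically into $\ell^1$. The noncommutative counterpart of $\ell^1$ is the trace class $S_1$.

\begin{defn}\label{defn:fr}
A Banach space $X$ is \emph{crudely finitely representable} in $S_1$ if there is a constant $C$ such that every finite dimensional subspace $E\subseteq X$ admits a linear map $T:E\to S_1$ with $\|x\|\le\|Tx\|_1\le C\|x\|$. It is \emph{finitely representable} in $S_1$ if this holds for every $C>1$.
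\end{defn}

\begin{thm}\label{thm:qwep}
For a von Neumann algebra $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is QWEP.
\item There is a bounded linear map from a QWEP C*-algebra onto $M$.
\item $M_*$ is crudely finitely representable in $S_1$.
\end{enumerate}
\end{thm}

The main work is the implication from (3) to (1) for a $\mathrm{II}_1$ factor. We prepare for it in the next three subsections.

\subsection{Unit columns and unit rows}

Let $N$ be a unital C*-algebra. Smaller matrices over $N$ are regarded as elements of $\cM_n(N)$ by adding zero entries. A function $\nu:\cM_n(N)\to\bR$ is \emph{invariant} if $\nu(\alpha x\beta)=\nu(x)$ for all scalar unitaries $\alpha,\beta\in\cM_n$.

\begin{defn}
A \emph{unit column} of length $m$ is a column $a=[\lambda_i^{1/2}u_i]_{i\le m}$, where $(\lambda_i)$ is a probability vector and $u_i\in\rU(N)$. A \emph{unit row} $b=[\mu_j^{1/2}v_j]_{j\le m}$ is defined in the same way. For a matrix $x$ over $N$, we write $axb$ for the block matrix $[(\lambda_i\mu_j)^{1/2}u_ixv_j]$, where $u_i$ and $v_j$ multiply $x$ entrywise. For $u,v\in\rU(N)$, put
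\[
\col(u,v)=\frac1{\sqrt2}\begin{bmatrix}u&0\\v&0\end{bmatrix},\qquad
\row(u,v)=\frac1{\sqrt2}\begin{bmatrix}u&v\\0&0\end{bmatrix}.
\]
\end{defn}

Let $\nu$ be an invariant function on $\cM_n(N)$ that is bounded on bounded sets. For $2m\le n$, let $\Sigma_m$ be the pointwise closed convex hull of the functions $x\mapsto\nu(axb)$ on $\cM_2(N)$, where $a$ and $b$ have length $m$. This set is pointwise compact. Define
\[ c_m=\max_{\nu'\in\Sigma_m}\ \inf_{u\in\rU(N)}\nu'(u). \]
The maximum is attained by upper semicontinuity. Since zero weights are allowed, $c_m$ increases with $m$.

\begin{lem}\label{lem:extremal}
If $4m\le n$, then there is $\nu'\in\Sigma_m$ such that for all $u,v\in\rU(N)$,
\[ \nu'(u)\ge c_m,\qquad\nu'(\col(u,v))\le c_{2m},\qquad\nu'(\row(u,v))\le c_{2m}. \]
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of elements of $\Sigma_m$ satisfying the first inequality for all $u$. It is nonempty, compact and convex. It is also invariant under left and right translation of the variable by elements of $\rU(N)$.

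Fix $\nu'\in\Sigma$ and columns $a_k=\col(u_k,v_k)$ for $1\le k\le r$. For every probability vector $(p_k)$, the function $x\mapsto\sum_kp_k\nu'(a_kx)$ on $N$ is the restriction of an element of $\Sigma_{2m}$. This is clear for the functions generating $\Sigma_m$, and follows in general by convexity and compactness. Hence
\[ \inf_{g\in\rU(N)}\sum_kp_k\nu'(a_kg)\le c_{2m}. \]
By the separation theorem in $\bR^r$, the closed convex hull of the vectors $(\nu'(a_kg))_k$ meets $(-\infty,c_{2m}]^r$. So some element of $\Sigma$ satisfies the second inequality at $a_1,\ldots,a_r$. By compactness, the set $\Sigma'$ of elements of $\Sigma$ satisfying it for all $u,v$ is nonempty.

The set $\Sigma'$ is compact and convex. It is invariant under left translation, since $g\col(u,v)=\col(gu,gv)$. Repeating the argument in $\Sigma'$ with rows and left translations gives the third inequality.
\end{proof}

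\subsection{Maps that almost preserve unitaries}

We first examine the case of equality in Lemma \ref{lem:extremal} for a seminorm coming from a predual.

\begin{lem}\label{lem:rigid}
Let $N$ be a unital C*-algebra, let $W$ be a von Neumann algebra and let $j:\cM_2(N)\to L^1(W)$ be linear, with $h=j(e_{11}\otimes1)\ge0$. Suppose that $\nu(x)=\|j(x)\|_1$ is invariant and that
\[ \nu(x\oplus x)=2\nu(x),\quad\nu(u)\ge1,\quad\nu(\col(u,v))\le1,\quad\nu(\row(u,v))\le1 \]
for all $x\in N$ and $u,v\in\rU(N)$. Then for every $u\in\rU(N)$ there is $w\in\rU(W)$ with $j(e_{11}\otimes u)=wh=hw$.
\end{lem}

\begin{proof}
Write $z_{kl}(x)=j(e_{kl}\otimes x)$. Since $\nu(x\oplus\pm x)=2\nu(x)$, it follows from \eqref{eq:clarkson} that $z_{11}(x)^*z_{22}(x)=z_{11}(x)z_{22}(x)^*=0$. By polarization,
\begin{equation}\label{eq:orth}
z_{11}(x)^*z_{22}(y)=z_{11}(x)z_{22}(y)^*=0\quad\text{for }x,y\in N.
\end{equation}
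Hence $\nu(x\oplus y)=\nu(x)+\nu(y)$.

For $u,v\in\rU(N)$ and signs $s,t$, let
\[ X_{s,t}=\frac12\begin{bmatrix}u&tu\\sv&stv\end{bmatrix}. \]
This is the product of $\col(u,sv)$ and a scalar unitary, so $\nu(X_{s,t})\le1$. The matrices $X_{s,t}\pm X_{-s,-t}$ are diagonal or antidiagonal with unitary entries, so $\nu$ is at least $2$ on each. Thus \eqref{eq:clarkson} gives $j(X_{s,t})^*j(X_{-s,-t})=0$. Expanding and averaging over $s$ and $t$, we obtain
\[ |z_{11}(u)|^2-|z_{12}(u)|^2=|z_{21}(v)|^2-|z_{22}(v)|^2. \]
The same argument with rows gives
\[ |z_{11}(u)|^2-|z_{21}(u)|^2=|z_{12}(v)|^2-|z_{22}(v)|^2. \]
Since $u$ and $v$ vary independently, all four expressions are constant. Adding the first and the last shows that $|z_{11}(u)|^2-|z_{22}(u)|^2$ does not depend on $u$. By \eqref{eq:orth}, its positive part is $|z_{11}(u)|^2$. Therefore $|z_{11}(u)|=h$ for every $u$.

Starting instead from $j(X_{s,t})j(X_{-s,-t})^*=0$, we find that $|z_{11}(u)^*|=h$. So the partial isometry in the polar decomposition of $z_{11}(u)$ commutes with $h$, and its initial and final projections both equal the support of $h$. Extend it by the identity to obtain $w$.
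\end{proof}

Call a seminorm on a vector space $V$ \emph{matricial} if it is a pointwise limit of seminorms $x\mapsto\Tr|Tx|$, where $T:V\to\cM_d$ is linear and $d<\infty$. This class is closed under sums, positive multiples, pointwise limits and composition with linear maps. From now on, limits over $\ell\in\bN$ are taken along a fixed free ultrafilter.

\begin{prop}\label{prop:almost}
Let $M$ be a $\mathrm{II}_1$ factor such that $M_*$ is crudely finitely representable in $S_1$. For $\ell\in\bN$, write $M=\cM_{4^\ell}\otimes N_\ell$. Then there are tracial QWEP algebras $\cP_\ell$ and unital linear maps $\sigma_\ell:N_\ell\to L^1(\cP_\ell)$ such that
\[ \lim_\ell\ \sup_{u\in\rU(N_\ell)}\dist_1(\sigma_\ell(u),\rU(\cP_\ell))=0. \]
\end{prop}

\begin{proof}
We begin by constructing seminorms that almost satisfy the hypotheses of Lemma \ref{lem:rigid}. Fix $\ell$, and give matrices over $N_\ell$ the norm $\|x\|_1=(\Tr\otimes\tau)|x|$. Extend the maps in Definition \ref{defn:fr} linearly, take a limit over the finite dimensional subspaces and average over the scalar unitaries. This gives an invariant matricial seminorm $\nu_0$ on $\cM_{4^\ell}(N_\ell)$ with $\|x\|_1\le\nu_0(x)\le C\|x\|_1$. On $\cM_{2^{\ell+1}}(N_\ell)$, define
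\[ \nu(x)=\frac1\ell\sum_{k=0}^{\ell-1}2^{-k}\nu_0(1_{2^k}\otimes x). \]
This seminorm has the same properties. In addition, by telescoping,
\begin{equation}\label{eq:double}
0\le2\nu(x)-\nu(x\oplus x)=\frac2\ell\big(\nu_0(x)-2^{-\ell}\nu_0(1_{2^\ell}\otimes x)\big)\le\frac{2C}\ell\|x\|_1
\end{equation}
for $x\in\cM_{2^\ell}(N_\ell)$.

Since $\|axb\|_1=\|x\|_1$ for unit columns $a$ and unit rows $b$, the numbers $c_m$ associated with $\nu$ lie in $[1,C]$. So there is $m\in\{1,2,4,\ldots,2^{\ell-1}\}$ with $c_{2m}-c_m\le C/\ell$. Let $\nu'$ be given by Lemma \ref{lem:extremal}. It is an invariant matricial seminorm on $\cM_2(N_\ell)$, and it inherits the outer bounds in \eqref{eq:double} for $x\in N_\ell$. Also, $\nu'(1)=\nu'(\col(1,1))$ lies in $[c_m,c_{2m}]$. Hence $\nu_\ell=\nu'/\nu'(1)$ satisfies the four displayed conditions of Lemma \ref{lem:rigid} up to an error of $2C/\ell$, uniformly over contractions $x$ and unitaries $u,v$.

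Next, choose linear maps $T_{\ell,i}:\cM_2(N_\ell)\to\cM_{d(\ell,i)}$ and an ultrafilter on the indices $i$ such that $\nu_\ell(x)=\lim_i\Tr|T_{\ell,i}x|$. After multiplying by unitaries and rescaling, we may assume that $h_{\ell,i}=T_{\ell,i}(e_{11}\otimes1)$ is positive with trace $1$. For $u\in\rU(N_\ell)$, let $\delta_{\ell,i}(u)$ be the minimum of
\[ \|T_{\ell,i}(e_{11}\otimes u)-wh_{\ell,i}\|_1+\|wh_{\ell,i}-h_{\ell,i}w\|_1 \]
over unitary matrices $w$. We claim that
\begin{equation}\label{eq:delta}
\lim_\ell\ \sup_{u\in\rU(N_\ell)}\ \lim_i\delta_{\ell,i}(u)=0.
\end{equation}

To see this, let $N=\prod_\ell N_\ell$ and $A=\prod_{\ell,i}\cM_{d(\ell,i)}$. Define $j:\cM_2(N)\to A^*=L^1(A^{**})$ by
\[ j(x)(y)=\lim_\ell\lim_i\Tr\big(T_{\ell,i}(x_\ell)y_{\ell,i}\big). \]
The norm of a functional of this form is the limit of the trace norms of its densities. So $\|j(x)\|=\lim_\ell\nu_\ell(x_\ell)$, and Lemma \ref{lem:rigid} applies with $W=A^{**}$. Given $u=(u_\ell)\in\rU(N)$, approximate the resulting unitary $w$ in the strong* topology by unitaries $w'\in A$. Then $\|j(e_{11}\otimes u)-w'h\|_1$ and $\|w'h-hw'\|_1$ can be made arbitrarily small. Therefore $\lim_\ell\lim_i\delta_{\ell,i}(u_\ell)=0$. Since the sequence $(u_\ell)$ was arbitrary, \eqref{eq:delta} follows.

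It remains to replace the densities by traces. Fix $\ell,i$ and drop these indices. Let $e\in L^\infty((0,\infty),\cM_d)$ be the projection $e(t)=1_{(t,\infty)}(h)$. Since $\int e(t)\,dt=h$, the formula $\int\Tr(\cdot)\,dt$ defines a tracial state on the corner $\cP=eL^\infty((0,\infty),\cM_d)e$. Define
\[ \rho:\cM_d\to L^1(\cP),\qquad\rho(z)=eh^{-1/2}zh^{-1/2}e, \]
with the inverse taken on the support of $h$. This map is completely positive and does not increase the trace, so it is an $L^1$-contraction. Moreover, $\rho(h)=e$.

Let $w$ attain the minimum $\delta=\delta(u)$. The Powers--St\o rmer inequality gives $\|wh^{1/2}-h^{1/2}w\|_2\le\delta^{1/2}$. So $\|wh-h^{1/2}wh^{1/2}\|_1\le\delta^{1/2}$, and hence
\[ \|\rho(T(e_{11}\otimes u))-ewe\|_1\le\delta+\delta^{1/2}. \]
If $m$ is the joint distribution of $h$ and $whw^*$, then \eqref{eq:joint} and the Cauchy--Schwarz inequality give Connes' estimate
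\[ \|wew^*-e\|_2^2=\int|s-t|\,dm(s,t)\le2\|wh^{1/2}w^*-h^{1/2}\|_2\le2\delta^{1/2}. \]
It follows that $\|e-|ewe|\|_1\le\|(1-e)we\|_2^2\le2\delta^{1/2}$. Since $\cP$ is finite, $ewe$ is the product of a unitary in $\cP$ and $|ewe|$. Thus $\rho(T(e_{11}\otimes u))$ is within $\delta+3\delta^{1/2}$ of $\rU(\cP)$ in $L^1$.

Restore the indices and let $\cP_\ell$ be the tracial ultraproduct over $i$ of the type I algebras $\cP_{\ell,i}$. It is QWEP. For $x\in N_\ell$, the densities $\rho_{\ell,i}(T_{\ell,i}(e_{11}\otimes x))$ define a limit functional on $\prod_i\cP_{\ell,i}$. The algebra $\cP_\ell$ is the direct summand of $(\prod_i\cP_{\ell,i})^{**}$ that supports the limit trace. Let $\sigma_\ell(x)\in L^1(\cP_\ell)$ be the restriction of the functional to this summand. Restriction is contractive, and it fixes the functionals given by families that are bounded in operator norm. So $\sigma_\ell$ is unital, and the result follows from \eqref{eq:delta}.
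\end{proof}

\subsection{A criterion for QWEP}

The algebras $N_\ell$ in Proposition \ref{prop:almost} vary with the error, so passing to the limit does not give an embedding of $M$. The following criterion tolerates a fixed error. Note that the functions $f$ and $g$ in it are completely arbitrary.

\begin{prop}\label{prop:criterion}
Let $N$ be a $\mathrm{II}_1$ factor, let $\cP$ be a tracial QWEP algebra and let $\sigma:N\to L^2(\cP)$ be a bounded linear map. Suppose that there are $\kappa>0$ and functions $f,g$ from $\rU(N)$ into the unit ball of $\cP$ such that
\[ \re\tau\big(\sigma(uv)(f(u)g(v))^*\big)\ge\kappa\quad\text{for all }u,v\in\rU(N). \]
Then $N$ is QWEP.
\end{prop}

\begin{proof}
Let $R=\|\sigma\|$, and apply $\sigma$ to matrices entrywise. By a \emph{modification} of $\sigma$, we mean a map of the form
\[ \sigma'(x)=\bigoplus_{k=1}^r\sigma(a_kxb_k)\in L^2(\cP'),\qquad\cP'=\bigoplus_{k=1}^r\cM_m(\cP). \]
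Here the $a_k$ are unit columns and the $b_k$ are unit rows of length $m$, and $\cP'$ has the trace $\tr=\bigoplus_kp_k(\Tr\otimes\tau)$ for a strictly positive probability vector $(p_k)$. Clearly $\|\sigma'(x)\|_2\le R\|x\|$.

We first show that modifications cannot degenerate. For $a=[\lambda_i^{1/2}u_i]$ and $b=[\mu_j^{1/2}v_j]$, consider the matrix $[(\lambda_i\mu_j)^{1/2}f(u_i)g(v_j)]$. It is the product of a column and a row, each of norm at most $1$ in both $L^\infty$ and $L^2$. The direct sum of these matrices over $k$ is an element $Y\in\cP'$ with
\[ \|Y\|\le1,\qquad\|Y\|_1\le1,\qquad\re\tr(\sigma'(1)Y^*)\ge\kappa. \]
Let $t_1=\kappa/4$ and $t_2=4R^2/\kappa$, and split $\sigma'(1)$ according to the spectrum of $|\sigma'(1)|$. The part below $t_1$ has operator norm at most $\kappa/4$, and the part above $t_2$ has $L^1$-norm at most $\kappa/4$. So the remaining part has $L^1$-norm at least $\kappa/2$, and
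\begin{equation}\label{eq:mass}
\tr1_{[t_1,t_2]}(|\sigma'(1)|)\ge\frac\kappa{2t_2}.
\end{equation}

Now let $F(t)=t-\log(1+t)$, and define an invariant function on all finite matrices over $N$ by
\[ \nu(x)=-(\Tr\otimes\tau)F(|\sigma(x)|^2). \]
The convex combinations of the functions $\nu(axb)$ are the functions $-(\Tr\otimes\tr)F(|\sigma'(x)|^2)$, where $\sigma'$ is a modification. The numbers $c_m$ lie in $[-R^2,0]$, so $c_{2m}-c_m\to0$. By Lemma \ref{lem:extremal}, there are modifications $\sigma_i:N\to L^2(\cP_i)$ and an ultrafilter such that for every $u\in\rU(N)$,
\begin{equation}\label{eq:defect}
\lim_i\Big(\tr F(A_i)+\tr F(B_i)-2\tr F\big(\tfrac12(A_i+B_i)\big)\Big)\le0,
\end{equation}
where $A_i=|\sigma_i(u)|^2$ and $B_i=|\sigma_i(1)|^2$. This comes from the inequality for $\col(u,1)$. The inequality for $\row(u,1)$ gives the same statement for $|\sigma_i(u)^*|^2$ and $|\sigma_i(1)^*|^2$. Multiplying $\sigma_i$ on the left by a unitary affects none of these estimates, so we may assume that $h_i=\sigma_i(1)\ge0$.

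Since $0\le F''\le1$,
\[ F(s)-F(t)-F'(t)(s-t)\ge\tfrac12(F'(s)-F'(t))^2\quad\text{for }s,t\ge0. \]
Put $C_i=(A_i+B_i)/2$. Integrate this inequality against the joint distributions of $(A_i,C_i)$ and $(B_i,C_i)$, and add the results. The linear terms cancel, so the expression in \eqref{eq:defect} is at least
\[ \tfrac12\|F'(A_i)-F'(C_i)\|_2^2+\tfrac12\|F'(B_i)-F'(C_i)\|_2^2. \]
Hence $\|F'(A_i)-F'(B_i)\|_2\to0$. A compactly supported Lipschitz function $\phi(t)$ on $(0,\infty)$ is a Lipschitz function of $F'(t^2)=t^2/(1+t^2)$. So by \eqref{eq:joint} again,
\begin{equation}\label{eq:moduli}
\|\phi(|\sigma_i(u)|)-\phi(h_i)\|_2\to0,\qquad\|\phi(|\sigma_i(u)^*|)-\phi(h_i)\|_2\to0.
\end{equation}

Since $\tr1_{[t,\infty)}(h_i)\le R^2/t^2$, the spectral distributions of the $h_i$ converge vaguely to a Radon measure on $(0,\infty)$. By \eqref{eq:moduli}, those of $|\sigma_i(u)|$ and $|\sigma_i(u)^*|$ have the same limit. Choose a compact interval $I\subseteq(0,\infty)$ containing $[t_1,t_2]$ whose endpoints are not atoms of this measure. By approximation, \eqref{eq:moduli} also holds for $1_I$ and for $\psi(t)=t^{-1}1_I(t)$.

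Let $q_i=1_I(h_i)$. By \eqref{eq:mass}, $0<\lim_i\tr q_i<\infty$. Define unital linear maps
\[ \pi_i:N\to L^1(q_i\cP_iq_i),\qquad\pi_i(x)=q_i\sigma_i(x)\psi(h_i). \]
For $u\in\rU(N)$, the element $w_i=\sigma_i(u)\psi(|\sigma_i(u)|)$ is a partial isometry. Its initial and final projections are $1_I(|\sigma_i(u)|)$ and $1_I(|\sigma_i(u)^*|)$, and both are asymptotic to $q_i$ in $L^2$. Hence the $L^1$-distance from $q_iw_iq_i$ to $\rU(q_i\cP_iq_i)$ tends to zero. Moreover,
\[ \|\pi_i(u)-q_iw_iq_i\|_1\le R\,\|\psi(h_i)-\psi(|\sigma_i(u)|)\|_2\to0. \]

After normalizing the traces, Lemma \ref{lem:jordan} gives a unital Jordan $*$-homomorphism from $N$ into a tracial QWEP algebra. So there is a nonzero $*$-homomorphism from $N$ or $N^{\mathrm{op}}$ into this algebra. It scales the unique trace of $N$, and is therefore a normal embedding into a corner. By (Q1), $N$ is QWEP.
\end{proof}

\subsection{Isomorphic invariance}

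\begin{proof}[Proof of Theorem \ref{thm:qwep}]
Clearly (1) implies (2). If a QWEP algebra $A$ maps onto $M$, then $M_*$ embeds isomorphically into $A^*$. So (2) implies (3) by (Q2) and (Q4). We now assume (3).

Suppose first that $M$ is a $\mathrm{II}_1$ factor, and let $\sigma_\ell$ be the maps from Proposition \ref{prop:almost}. Every contraction $x\in N_\ell$ is the average of two unitaries. So we can choose contractions $\pi_\ell(x)\in\cP_\ell$ with
\[ \lim_\ell\ \sup_{\|x\|\le1}\|\sigma_\ell(x)-\pi_\ell(x)\|_1=0. \]
By Lemma \ref{lem:jordan}, the maps $\pi_\ell$ induce a unital Jordan $*$-homomorphism $\pi$ from $\prod N_\ell$ into the tracial ultraproduct of the $\cP_\ell$.

Write $N_\ell=\cM_3\otimes\tilde N_\ell$. For unitaries $u,v\in\prod\tilde N_\ell$, the Jordan identity gives
\[ \pi(e_{13}\otimes uv)=\pi(e_{12}\otimes u)\pi(e_{23}\otimes v)+\pi(e_{23}\otimes v)\pi(e_{12}\otimes u). \]
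Since $\tau\circ\pi$ is tracial, the squared $L^2$-norm of this element is $\frac12\tau(\pi(e_{11}+e_{33}))=\frac13$. The sequences $u,v$ are arbitrary, so the corresponding limits are uniform. We can therefore fix one $\ell$ for which $\sigma_\ell$ is bounded and the following holds. With
\[ f(u)=\pi_\ell(e_{12}\otimes u),\quad g(v)=\pi_\ell(e_{23}\otimes v),\quad y_{u,v}=f(u)g(v)+g(v)f(u), \]
all $u,v\in\rU(\tilde N_\ell)$ satisfy
\[ \|\sigma_\ell(e_{13}\otimes uv)-y_{u,v}\|_1\le\tfrac1{100},\qquad\|y_{u,v}\|_2^2\ge\tfrac3{10}. \]

Apply Theorem \ref{thm:GT}(2) to the form $(x,y)\mapsto\tau(\sigma_\ell(x)y)$ to obtain a positive functional $\omega$ on $\cP_\ell$. There are projections of trace arbitrarily close to $1$ on which the singular part of $\omega$ vanishes, and others on which the density of its normal part is bounded. Taking a meet, we find a projection $p$ with $\tau(1-p)\le1/400$ such that $\omega$ is dominated by a multiple of $\tau$ on $p\cP_\ell p$. By duality,
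\[ \sigma(x)=p\,\sigma_\ell(e_{13}\otimes x)\,p \]
defines a bounded map from $\tilde N_\ell$ into $L^2(\cP_\ell)$. Since $\|y_{u,v}\|\le2$, we have $\|\sigma(uv)-y_{u,v}\|_1\le1/50$, and so
\[ \re\tau(\sigma(uv)y_{u,v}^*)\ge\tfrac3{10}-\tfrac2{50}>\tfrac14. \]
Let $\cP=\cP_\ell\oplus\cP_\ell^{\mathrm{op}}$, with the average of the two traces. In this algebra, the product of $(f(u),f(u))$ and $(g(v),g(v))$ has as its coordinates the two summands of $y_{u,v}$. Hence the maps $(\sigma,\sigma)$, $(f,f)$ and $(g,g)$ satisfy the hypothesis of Proposition \ref{prop:criterion} with $\kappa=1/8$. It follows that $\tilde N_\ell$ is QWEP, and so is $M$, which is a matrix algebra over it.

For the general case, note that $M^*$ is crudely finitely representable in $S_1$ by the principle of local reflexivity. So (3) passes to every von Neumann algebra whose predual embeds into $M^*$. This includes corners of $M$, ranges of conditional expectations on $M$, and the von Neumann algebras generated by arbitrary representations of $M$.

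Suppose that $M$ is tracial. By the Krein--Milman theorem, $\tau$ is a weak* limit of finite convex combinations $\tau_i$ of extreme tracial states on $M$. The von Neumann algebra generated by the GNS representation of $\tau_i$ is a finite direct sum of finite factors satisfying (3), so it is QWEP. There is a trace-preserving embedding of $M$ into the tracial ultraproduct of these algebras. Hence $M$ is QWEP.

If $M$ is semifinite, then its corners of finite trace are QWEP, and (Q3) applies.

Finally, suppose that $M$ is of type III, so that $M\cong M\mathbin{\overline\otimes}\B(L^2(\bR))$. The continuous core of $M$ is semifinite. It is the fixed point algebra of an action of $\bR$ on $M\mathbin{\overline\otimes}\B(L^2(\bR))$, and $M$ is the fixed point algebra of the dual action on the core \cite[Chapters X and XII]{Tak}. Averaging with an invariant mean gives conditional expectations onto both fixed point algebras. The first shows that the core satisfies (3), and hence is QWEP. The second then shows that $M$ is QWEP. Since every von Neumann algebra is the direct sum of a semifinite part and a type III part, the proof is complete.
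\end{proof}

\begin{cor}\label{cor:invariant}
Let $A$ and $B$ be C*-algebras, and suppose that there is a bounded linear map from $A$ onto $B$. If $A$ is QWEP, then so is $B$. In particular, QWEP is invariant under isomorphisms of Banach spaces.
\end{cor}

\begin{proof}
The second adjoint maps $A^{**}$ onto $B^{**}$. Apply (Q2) and Theorem \ref{thm:qwep}.
\end{proof}

\begin{rem}
A $\mathrm{II}_1$ factor with separable predual is QWEP if and only if it embeds into an ultrapower of the hyperfinite $\mathrm{II}_1$ factor \cite{Kir}. So Connes embeddability is determined by the isomorphism class of the Banach space $M$, and also by that of $M_*$. By \cite{JNVWY}, there is a $\mathrm{II}_1$ factor that is not a Banach space quotient of any $\B(H)$, and whose predual does not embed isomorphically into any ultrapower of $S_1$.
\end{rem}

\subsection{Noncommutative embedding theorem}

We conclude by returning to simplices. The \emph{distortion} of an injective map between metric spaces is the product of the Lipschitz constants of the map and its inverse. For a finite metric space $X$, let $d(X)$ be the infimum of the distortions of all embeddings of $X$ into the state spaces of matrix algebras.

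\begin{thm}[Noncommutative embedding theorem]
Let $K$ be an nc simplex, and let $d(K)$ be the supremum of $d(X)$ over finite sets $X\subseteq K_1$ (with $d(K)=1$ if $K_1$ is a point). Then $d(K)=1$ if $\rA(K)^{**}$ is QWEP, and $d(K)=\infty$ otherwise.
\end{thm}

\begin{proof}
Let $M=\rA(K)^{**}$. The map
\[ z\mapsto\frac12\begin{bmatrix}0&z\\z^*&0\end{bmatrix} \]
is a real linear trace norm isometry into the self-adjoint operators of trace zero. So every finite set of matrices embeds with distortion one into a set of density matrices, after adding a multiple of the identity and rescaling. If $M$ is QWEP, then it follows from (Q4) that $d(K)=1$.

Conversely, suppose that $d(K)<\infty$. Let $E$ be the real span of self-adjoint functionals $\phi_1,\ldots,\phi_r\in M_*$ that vanish at $1$. For $|t_k|\le1$, the functionals $\sum|\phi_k|+\sum t_k\phi_k$ are positive and all have the same norm. So $K_1$ contains a scaled translate of the unit ball of $E$. Hence every finite subset of this ball embeds into $S_1$ with distortion at most $2d(K)$.

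Bourgain's discretization theorem \cite{GNS} states that if a sufficiently fine net in the ball of a finite dimensional real normed space embeds into an infinite dimensional Banach space with distortion $D$, then the space embeds linearly with distortion at most $2D$. Thus $E$ embeds linearly into $S_1$ with distortion at most $4d(K)$. By the first paragraph, we may take the range to consist of self-adjoint operators. Complexifying and adding one dimension changes the distortion by at most a universal factor. Therefore $M_*$ is crudely finitely representable in $S_1$, and $M$ is QWEP by Theorem \ref{thm:qwep}.
\end{proof}

\begin{example}
The nc state space of the full group C*-algebra $\mathrm{C}^*(\bF_2)$ is an nc simplex. This algebra is not QWEP, by \cite{Kir} and \cite{JNVWY}. So for every $D$, there is a finite set of states on $\mathrm{C}^*(\bF_2)$ whose mutual distances cannot be reproduced, up to a factor of $D$, by density matrices of any size.
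\end{example}

\end{document}
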